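\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\poly}{\operatorname{poly}}

\title{A sampling lopsided Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an exactly uniform sampler for constraint satisfaction problems whose variables must form permutations, the main setting of the lopsided Lov\'asz Local Lemma. If each constraint forbids one assignment to at most $k$ variables, it suffices that $512k^3p(\Delta+1)^2\le1$, where $p$ bounds the violation probabilities and $\Delta$ is the dependency degree. The exponent $2$ is optimal unless $\mathrm{NP}=\mathrm{RP}$. The best previous exponent was $786$, or $32$ for uniform instances. For fixed local parameters the expected running time is linear. The sampler extends to arbitrary predicates, to random perfect matchings and Hamilton cycles, and to approximate counting. In several classical applications it goes beyond the quadratic condition and comes within a constant factor of the threshold for existence. In particular, it samples Latin transversals of $N\times N$ arrays, and rainbow Hamilton cycles of $K_N$, when each symbol or color is used at most $cN$ times, for an absolute constant $c>0$.
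\end{abstract}

\section{Introduction}

The Lov\'asz Local Lemma (LLL) is mostly used in two kinds of probability space. In the first, the variables are independent. Here the range of efficient sampling has just been determined up to a constant factor: it is $p\Delta^2=O(1)$, by work of Liu, Wang, Yin, Zhang, and Zhou~\cite{LWYZZ}, Achlioptas~\cite{Ach}, and Jain, Mizgerd, and Pham~\cite{JMP}. In the second, for which Erd\H{o}s and Spencer~\cite{ES} introduced the lopsided LLL, the random object is a permutation or a tuple of permutations. Transversals, packings, matchings, and Hamilton cycles are found this way. The only general sampler that we know of in this setting, due to He, Qiu, and Sun~\cite{HQS}, requires $pk^{518}\Delta^{786}=O(1)$. We lower the exponent of $\Delta$ to its optimal value, $2$.

The obstacle is that a permutation has no independent parts. With independent variables, one can delete the constraints around a region and redraw the region without disturbing anything else. In a permutation, a variable can get a new value only by taking it from another variable, which may lie anywhere in the instance. We compute the bias caused by such an exchange exactly, as a signed sum of terms of the same kind as the one being repaired. A random walk then cancels the negative terms against the positive ones. The algorithm never has to estimate the number of solutions of any instance.

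\subsection{Results}

An instance has $n$ variables, partitioned into \emph{blocks} of arbitrary sizes. A block of $N$ variables has its own set of $N$ values. An \emph{assignment} is a bijection from variables to values in every block, and probabilities refer to a uniformly random assignment. A constraint is an arbitrary predicate on at least one and at most $k$ variables, where $k\ge2$. Each variable occurs in at most $d\ge1$ constraints, and each constraint is violated with probability at most $p$.

We call both variables and values \emph{points}. The \emph{load} of a variable is the expected number of violated constraints that contain it. The load of a value is the expected number of violated constraints that contain the variable taking this value. Let $\lambda$ be the largest load of a point. Variables have load at most $pd$, but values cannot be ignored: if every variable of a block refuses the same value, then $d=1$ and $p=1/N$, and there is no solution.

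The algorithm is given the scopes of the constraints and can evaluate the predicates. We charge unit cost for an evaluation, an arithmetic operation, or a uniform random draw.

\begin{theorem}[Sampling in the lopsided regime]\label{thm:main}
Given an instance with
\[
 512\,k^3d\lambda\le1,
\]
one can generate an exactly uniform solution in expected time $n\poly(k,d)$. For $0<\delta\le1$, one can estimate the number of solutions within a factor $1\pm\delta$, with probability at least $3/4$, in expected time $(n/\delta)^2\poly(k,d)$.
\end{theorem}

The hypothesis takes a familiar form in the following three cases.

\begin{enumerate}[leftmargin=*]
\item \emph{Atomic constraints.} Suppose that each constraint forbids one assignment to its scope, and that this assignment shares a variable or a value with those of at most $\Delta$ other constraints. This is the model of~\cite{ES,HS,HQS}. Then $d\le\Delta+1$ and $\lambda\le p(\Delta+1)$, so it suffices that
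\[
 512\,k^3p(\Delta+1)^2\le1.
\]

\item \emph{Independent variables.} An ordinary variable with $N$ values becomes a block when we add $N-1$ unconstrained variables. Then $\lambda\le pd$, and $512k^3pd^2\le1$ suffices.

\item \emph{Symmetric constraints.} Suppose that a group of relabelings of the values preserves every constraint and is transitive on the values of each block. Within a block, the loads of the values and the loads of the variables have the same sum. So again $\lambda\le pd$, and $512k^3pd^2\le1$ suffices.
\end{enumerate}

The third case covers a random copy of any vertex-transitive graph or hypergraph, such as a perfect matching or a Hamilton cycle, subject to predicates on the subgraphs that it induces on sets of at most $k$ vertices. The values are the vertices of the graph being copied. It also covers cardinality constraints. For example, split the vertices of a $k$-uniform hypergraph of maximum degree $d$ into arbitrary groups of sizes divisible by $Q$. If $512k^3d^2\le Q^{k-1}$, we can sample the proper $Q$-colorings that use all colors equally often in every group.

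The exponent is optimal. Approximately counting the solutions of monotone $k$-CNF formulas is NP-hard once $d\ge5\cdot2^{k/2}$~\cite{BGGGS}. These formulas fall under the first two cases, and a sampler for them and their subformulas would give a counter. Thus no condition $\poly(k)\,p\Delta^{2-\varepsilon}\le1$ suffices, unless $\mathrm{NP}=\mathrm{RP}$. We do not claim that the factor $k^3$ is optimal, and for independent variables it is absent from~\cite{LWYZZ,Ach,JMP}. In the generality of Theorem~\ref{thm:main}, however, a factor nearly linear in $k$ is needed even for a solution to exist (Section~\ref{sec:predicates}).

Theorem~\ref{thm:main} comes from a reduction of sampling to a local task, which we now state. An \emph{edge} is a pair consisting of a variable and a value of the same block, so assignments are perfect matchings. For a matching $M$, let $\vbl(M)$ be its set of variables and let $P(M)$ be the probability that a random assignment contains $M$. We describe an instance by a family $H$ of nonempty matchings, called \emph{patterns}, with repetitions allowed. A solution is an assignment that contains no pattern.

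A \emph{halo} is a monotone map $R$ from matchings to sets of variables, with $R(\varnothing)=\varnothing$ and $R(K)\supseteq\vbl(K)$. Given a matching $K$ and a point $v$, a pattern $A$ is \emph{eligible} for $(K,v)$ if
\begin{enumerate}[label=(\roman*),nosep]
\item $A$ touches $v$, and $A\cup K$ is a matching;
\item $A$ has a variable outside $R(K)$; and
\item $A\cap K=\varnothing$, unless $K$ touches $v$.
\end{enumerate}
A sequence $(v_1,A_1),\ldots,(v_r,A_r)$ is \emph{admissible} if each $A_i$ is eligible for $(K_{i-1},v_i)$, where $K_i=A_1\cup\cdots\cup A_i$ and $K_0=\varnothing$. A \emph{guide of width $s$} consists of a halo and of subprobability distributions $q(\cdot\mid K,v)$ on $H$ such that every admissible sequence satisfies
\begin{equation}\label{eq:guide}
 |R(K_r)|\le sr,
 \qquad
 \prod_{i=1}^r q(A_i\mid K_{i-1},v_i)\ge(32s)^rP(K_r).
\end{equation}
In words, a guide proposes clusters of violations more often than they occur in a random assignment.

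\begin{theorem}[Reduction to a guide]\label{thm:guide}
Let $H$ have a guide of width $s$. Suppose that computing $R(K)$, drawing from $q(\cdot\mid K,v)$, and evaluating $q(A\mid K,v)$ take expected time $\tau(1+|K|)^{O(1)}$. Suppose also that the patterns that lie in a given matching and touch a given point can be listed in time $\tau$. Then $H$ has a solution, and an exactly uniform one can be generated in expected time $n\tau\poly(s)$. The number of solutions can be estimated as in Theorem~\ref{thm:main} in expected time $(n/\delta)^2\tau\poly(s)$.
\end{theorem}

\subsection{The linear regime}

In the best-known applications of the lopsided LLL, $p\Delta$ is a constant and $p\Delta^2$ is large. The hard instances in this range rely on a few edges, each of which makes a violation likely by itself. The applications have no such edges, and Theorem~\ref{thm:guide} can use this. Give each edge in a block of size $N$ the \emph{density} $1/N$.

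\begin{theorem}[Pairwise conflicts]\label{thm:pairs}
Let $H$ be a list of patterns of size one or two. Suppose that the forbidden single edges at any point have total density at most $1/768$. Suppose also that, for every edge $e$, the edges $f$ with $\{e,f\}\in H$ have total density at most $1/768$. Then an exactly uniform solution can be generated in expected polynomial time, and the number of solutions has a fully polynomial randomized approximation scheme.
\end{theorem}

For example, we can sample and count the Latin transversals of any $N\times N$ array in which no symbol occurs more than $N/768$ times. Erd\H{o}s and Spencer~\cite{ES} proved existence for $(N-1)/16$ occurrences, and existence can fail for $N$. Likewise, we can sample the edge-disjoint placements of two $N$-vertex graphs with maximum degrees $D_1,D_2$ whenever $D_1D_2\le N/768$. The existence theorem of Sauer and Spencer~\cite{SS} requires $D_1D_2<N/2$.

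\begin{theorem}[Rainbow spanning subgraphs]\label{thm:rainbow}
Let $G$ have $N$ vertices and maximum degree $D\ge1$. Color the edges of $K_N$ so that no color is used more than $N/(35000D^3)$ times. Then the conclusions of Theorem~\ref{thm:pairs} hold for the copies of $G$ in $K_N$ whose edges have distinct colors.
\end{theorem}

For fixed $D$ this matches, up to the constant, the existence theorems of Albert, Frieze, and Reed~\cite{AFR} for Hamilton cycles and of B\"ottcher, Kohayakawa, and Procacci~\cite{BKP} for general $G$. We know of no earlier polynomial-time sampler for these three problems in these ranges. We have not optimized any of the constants.

\section{Related work}\label{sec:related}

Our algorithm joins two lines of work. From the sampling LLL for independent variables it takes the insertion of constraints by signed expansions. From the lopsided LLL it takes the exchange of two values.

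\subsection{Sampling with independent variables}

Moitra~\cite{Moitra} initiated approximate counting and sampling under general LLL-type conditions, and Wang and Yin~\cite{WY} organized the problem around adding one constraint at a time. Liu et al.~\cite{LWYZZ} reached $4\mathrm ep(\Delta+1)^2\le1$ for counting by grouping inclusion--exclusion according to the $2$-trees of Alon~\cite{Alon}. Three samplers followed. Achlioptas~\cite{Ach} converts the signs of such an expansion into the directions of a flow, whose weights are counts of subinstances. Jain, Mizgerd, and Pham~\cite{JMP} route a signed flow through recursively built auxiliary states and bound its energy. The third version of~\cite{LWYZZ} gives an exact sampler with near-linear expected running time.

We borrow from all three. Lemma~\ref{lem:flow} is the absorption and occupation argument of~\cite{Ach}, applied on a recursive state space like that of~\cite{JMP}. Tossing a fair coin between testing the new constraint and proposing a negative term, and reusing the sample after a failure, is the scheme of~\cite{LWYZZ}; such reuse goes back to Fill and Huber~\cite{FH}. Our halo plays the part of the neighborhood of a $2$-tree. All three samplers depend on redrawing a region independently of the rest of the assignment. What is new here is a signed replacement for that step, and a way to bound and generate the resulting terms without independence.

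\subsection{Permutations and switchings}

Lu and Sz\'ekely~\cite{LS} extended the lemma of~\cite{ES} to random injections. Harris and Srinivasan~\cite{HS} made it constructive for permutations, and Achlioptas and Iliopoulos~\cite{AI} and Harvey and Vondr\'ak~\cite{HV} gave algorithms for more general spaces. Their outputs are not uniform in general. Harris~\cite{Harris} isolated the useful fact that the partner in an exchange can be chosen without looking at the permutation.

He, Qiu, and Sun~\cite{HQS} proved the first sampling LLL for permutations. Their sampler is approximate, and it needs atomic constraints and sufficiently large blocks. When all blocks have size $N$ and all constraints have the same arity $k\ge24$, their condition improves to $N^k\ge Ck^{24}\Delta^{32}$ for a constant $C$. If all patterns have size one, the problem is that of the permanent and needs no LLL condition~\cite{JSV}.

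Exchanges have long been used for exact sampling in the switching method of McKay and Wormald~\cite{MW}, which corrects their bias by rejection and restarting. We correct it by cancellation, in the manner of the involution principle of Garsia and Milne~\cite{GM}.

\section{How the sampler works}\label{sec:overview}

This section is informal, and the proofs do not depend on it.

The sampler starts from a uniformly random assignment and runs one round for each variable. A round receives a uniform solution of a subfamily $F$ and must produce a uniform solution of a larger family $J$. If the current assignment avoids the new patterns, it already has the right law. Otherwise it contains a new pattern $A$, and it is uniform subject to that fact and to the tests it has passed. We say that the edges of $A$ are \emph{pinned}. We want to remove this conditioning, recover a uniform solution of $F$, and try again.

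\subsection{Unpinning an edge}

Take one block of size $N$. Let $F$ forbid a single edge $f=(y,v)$, and suppose that a disjoint edge $e=(a,u)$ is pinned. To unpin $e$, we exchange the values of $a$ and of a uniformly random variable $x$. The result avoids $f$, but it is not a uniform solution of $F$. The solutions in which $y$ has value $u$ and $a$ has value $v$ never appear. They would have come from $x=y$ and an assignment containing both $e$ and $f$, and our input avoids $f$.

So the output law is a multiple of the desired law, \emph{minus} a small term in which one more pattern is pinned. The same happens in general: there is a negative term for each possible partner $x$ and each pattern at $x$. The operation of ceasing to enforce a pattern also creates a negative term. We treat each new term in the same way as the first, and obtain a tree of identities. One leaf of the tree carries the solutions of $J$. All other nonempty leaves carry positive or negative multiples of the solutions of $F$.

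\subsection{Walking on the tree}

The algorithm moves on this tree while holding a single assignment. It goes down along positive nodes and up along negative ones, where it undoes the operations. It enters either at the root or at a negative leaf, and it leaves at a positive leaf. If the entry points are chosen in the right proportions, every exit receives exactly its own measure. The walk then delivers either a uniform solution of $J$, which ends the round, or a uniform solution of $F$, which allows another attempt.

\subsection{Keeping the tree small}

Two things remain: the tree must have small total mass, and we must be able to choose a negative leaf with the right probability. A single random procedure does both. It uses the guide to descend the tree, and it reaches each node with probability exponentially larger than the node's weight.

Patterns that overlap heavily with the pinned edges are too likely to be treated as small corrections. We deal with them by reading the values of all variables in the halo, which decides them. In a permutation this has a cost, since every value read makes the remaining edges more likely. The procedure therefore chooses all patterns of a cluster first and the halo values afterwards. In that order the halo values cost nothing.

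\section{Sampling from a signed tree}\label{sec:flow}

Consider a rooted tree, possibly infinite, in which each node has finitely many children. Each node $\alpha$ has a finite set $\Omega_\alpha$ and a \emph{multiplicity} $m_\alpha>0$. A \emph{state} is a pair $(\alpha,\sigma)$ with $\sigma\in\Omega_\alpha$, and its \emph{mass} is $m_\alpha$.

The \emph{junction} at an internal node $\alpha$ consists of $\alpha$ and its children. One member of the junction is called the \emph{whole}, and the others are its \emph{parts}. We assume that each junction has two Markov kernels. The \emph{split} maps states of the whole to states of the parts, and the \emph{merge} goes in the other direction. Each kernel must send the mass measure on its domain to the mass measure on its range.

Give the nodes signs as follows. The root is positive. If $\alpha$ is the whole of its junction, all its children have the sign of $\alpha$. Otherwise the whole has the sign of $\alpha$, and the remaining children have the opposite sign.

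The \emph{walk} stops when it is at a positive leaf. At any other positive node it uses that node's junction, and at a negative node it uses the junction of the parent. It applies the split if the current node is the whole of this junction, and the merge otherwise. We call the root and the negative leaves \emph{sources}.

\begin{lemma}[Exit law]\label{lem:flow}
Suppose that the total mass is finite. For some $\theta>0$, start the walk at each state $(\alpha,\sigma)$ of a source with probability $\theta m_\alpha$, and with the remaining probability do not start it. Then the expected number of visits to any state $(\alpha,\sigma)$ is at most $\theta m_\alpha$. If $\alpha$ is a positive leaf, the walk stops at $(\alpha,\sigma)$ with probability exactly $\theta m_\alpha$.
\end{lemma}

\begin{proof}
At the junction of $\alpha$, call a member an input if it is $\alpha$ and positive, or if it is a negative child. Call the other members outputs. By the sign rule, the whole is either the only input or the only output. Hence one step of the walk sends the mass of the inputs to the mass of the outputs. A source is an output of no junction, and every other node is an output of exactly one. Thus
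\begin{equation}\label{eq:balance}
 m=a+m\Pi,
\end{equation}
where $m$ is the mass measure, $a$ is its restriction to the sources, and $\Pi$ is the transition matrix, with zero rows at the positive leaves.

Iterating~\eqref{eq:balance} gives $\sum_{j\ge0}a\Pi^j\le m$. This is the bound on visits. Since $m$ is finite, a walk that starts also stops almost surely. Summing~\eqref{eq:balance} over all states shows that the sources and the positive leaves have the same total mass. The stopping probabilities therefore have the same sum as their upper bounds $\theta m_\alpha$, so each equals its bound.
\end{proof}

\section{Constructing the insertion tree}\label{sec:tree}

Fix a family $H$ with a guide of width $s$. Write $H_v$ for the patterns touching a point $v$, and $H_T$ for those touching a set of points $T$. For $E\subseteq H$ and a matching $\Gamma$, put
\[
 \Omega(E,\Gamma)=\{\sigma:\ \sigma\supseteq\Gamma\text{ and }\sigma\text{ contains no pattern of }E\}.
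\]
Let $Z(E)=|\Omega(E,\varnothing)|$. Let $z(E\mid\Gamma)=|\Omega(E,\Gamma)|/|\Omega(\varnothing,\Gamma)|$ be the conditional probability of avoiding $E$, and put $z(E)=z(E\mid\varnothing)$.

Order the variables as $x_1,\ldots,x_n$, and let $F_i$ consist of the patterns that use only the first $i$ variables. In this section and the next we fix a round $i$ and write $F=F_{i-1}$ and $J=F_i$. Note that $F=J\setminus H_{x_i}$.

\subsection{Two identities}

Order the patterns, and let $S_{<A}$ denote the members of $S\subseteq H$ that precede $A$. Classifying an assignment by the first pattern of $S$ that it contains gives
\begin{equation}\label{eq:first}
 \Omega(E,\Gamma)=\Omega(E\cup S,\Gamma)\ \sqcup\
 \bigsqcup_{A\in S}\Omega(E\cup S_{<A},\Gamma\cup A).
\end{equation}
Here and below, terms for which $\Gamma\cup A$ is not a matching are omitted. The second identity describes an exchange.

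\begin{lemma}[Exchange]\label{lem:exchange}
Let $e=(a,u)\in\Gamma$, and let $X$ be the set of variables in the block of $a$ that $\Gamma-e$ does not touch. For $\sigma\supseteq\Gamma$ and $x\in X$, obtain $\sigma^x$ from $\sigma$ by exchanging the values of $a$ and $x$, so that $\sigma^a=\sigma$. Suppose that no pattern of $E$ touches $a$ or $u$. Then $(x,\sigma)\mapsto\sigma^x$ is a bijection
\[
 \bigsqcup_{x\in X}\{x\}\times\Omega(E\setminus H_x,\Gamma)
 \ \longrightarrow\ \Omega(E,\Gamma-e).
\]
Consequently, $z(E\mid\Gamma)\le z(E)$ whenever no pattern of $E$ touches a point of $\Gamma$.
\end{lemma}

\begin{proof}
For $E=\varnothing$ the map is a bijection, because $x$ is the variable with value $u$ in $\sigma^x$. The assignments $\sigma$ and $\sigma^x$ agree outside $a$ and $x$. The edges of $\sigma^x$ at these variables touch $a$ and $u$, so no pattern of $E$ uses them. Hence a pattern of $E$ lies in $\sigma^x$ if and only if it lies in $\sigma$ and does not touch $x$. This proves the first claim.

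It follows that $|X|\,|\Omega(E,\Gamma)|\le|\Omega(E,\Gamma-e)|$, with equality for $E=\varnothing$. Thus $z(E\mid\Gamma)\le z(E\mid\Gamma-e)$, and we can remove the edges of $\Gamma$ one by one.
\end{proof}

\subsection{The four moves}

Each node $\alpha$ of our tree carries a pair $(E,\Gamma)$, and $\Omega_\alpha=\Omega(E,\Gamma)$. The edges of $\Gamma$, and their variables, are \emph{pinned}. An internal node makes one of the moves below. Every move other than a reveal has one \emph{default child} and some \emph{pattern children}. Children inherit the multiplicity of their parent, except in a release.

\begin{description}[leftmargin=1.5em]
\item[Reveal an unpinned variable $x$.] There is a child $(E,\Gamma+(x,u))$ for every unused value $u$ of the block. The parent is the whole.

\item[Restore a point $v$.] This is done only when $\Gamma=\varnothing$. Put $S=(F\setminus E)\cap H_v$. The default child is $(E\cup S,\varnothing)$, and there is a pattern child $(E\cup S_{<A},A)$ for each $A\in S$. The parent is the whole.

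\item[Clear a pinned variable $a$.] Let $(a,u)\in\Gamma$ and put $S=E\cap(H_a\cup H_u)$. The default child is $(E\setminus S,\Gamma)$, and there is a pattern child $((E\setminus S)\cup S_{<A},\Gamma\cup A)$ for each $A\in S$. The default child is the whole.

\item[Release a pinned variable $a$.] This is done only when no pattern of $E$ touches either end of the edge $e\in\Gamma$ at $a$. Take $X$ from Lemma~\ref{lem:exchange}, and put $S^x=E\cap H_x$. The default child is $(E,\Gamma-e)$. There is a pattern child $((E\setminus S^x)\cup S^x_{<A},\Gamma\cup A)$ for each $x\in X$ and $A\in S^x$. All children have multiplicity $m_\alpha/|X|$. The default child is the whole.
\end{description}

In the first three moves, the sets of the parts partition the set of the whole. This is immediate for a reveal, and it is~\eqref{eq:first} for the other two. The split and the merge leave the assignment unchanged.

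In a release, the merge sends $\sigma$ to $\sigma^x$. At the parent it chooses $x\in X$ uniformly, and at a pattern child it uses that child's $x$. The split recovers $(x,\sigma)$ from $\sigma^x$. It moves with $\sigma$ to the parent if $\sigma$ contains no pattern of $S^x$, and otherwise to the child indexed by $x$ and the first such pattern. By Lemma~\ref{lem:exchange} and~\eqref{eq:first}, the states of the whole are in bijection with $|X|$ copies of each state of the parent, together with one copy of each state of the pattern children. Given the multiplicities, both kernels preserve mass.

Each pattern child has a \emph{chosen pattern} $A$ and an associated point: the point restored, the variable cleared, or the partner $x$ in a release. The chosen pattern touches this point. In a clearing move this holds because $A$ touches $a$ or $u$ and is compatible with $\Gamma$, and so contains $(a,u)$.

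\subsection{The order of the moves}

The root is $(F,\varnothing)$, with multiplicity $1$. It restores $x_i$, with $S=J\setminus F$ in place of the usual set. Its default child $(J,\varnothing)$ is a leaf, the \emph{target}.

Along a path from the root, a \emph{phase} begins at each pattern child of a restoring move, and it ends when $\Gamma$ next becomes empty. The \emph{core} $K$ is the union of the patterns chosen so far in the current phase. Between phases, $K=\varnothing$. A variable is \emph{cleared} once the path has taken the default child of a move clearing it in the current phase, and \emph{released} once it has taken the default child of a move releasing it. We also keep a list of points, initially empty. The default child of a release appends both ends of the released edge. The default child of a restoring move removes the entry restored.

Every node other than the root and the target follows the first rule that applies.
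\begin{enumerate}[leftmargin=*]
\item If a variable of $R(K)$ has not yet been pinned in this phase, reveal the least one.
\item If $\Gamma$ contains a pattern of $E$, the node is a \emph{dead leaf}. It has no states.
\item If a pinned variable is not cleared, clear the least one, giving priority to $\vbl(K)$.
\item If $\Gamma\ne\varnothing$, release the least pinned variable.
\item If the list is nonempty, restore its first point.
\item Otherwise the node is a \emph{return leaf}.
\end{enumerate}
The \emph{rank} of a node is the number of patterns chosen on the path to it. Only the root and the target have rank zero.

\begin{lemma}[Paths in the tree]\label{lem:paths}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Once a variable is cleared, no pattern of $E$ touches either end of its edge for the rest of the phase. No variable becomes pinned twice in a phase. The patterns chosen in a phase, with their associated points, form an admissible sequence.
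\item The path to a node of rank $r\ge1$ pins at most $sr$ edges, takes at most $4sr$ default children, and has length at most $5sr$.
\item If $T$ is the set of ends of these edges, then $E\supseteq F\setminus H_T$ at the node. Every return leaf carries $(F,\varnothing)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) During a phase $E$ only shrinks, which gives the first claim. In particular, the releases in rule~4 are legal. A released variable lies in no pattern of $E$ and is not revealed again, so it is not pinned again.

The first pattern of a phase is eligible because $K=\varnothing$. Let $A\in E$ be a later one. Each edge of $K$ is either pinned, and then compatible with $A$, or released, and then untouched by $A$. So $A\cup K$ is a matching. As rule~2 did not apply, $A$ has an edge outside $\Gamma$. The variable of this edge is neither pinned nor released. As rule~1 did not apply, it lies outside $R(K)$. Finally, unless the move clears a variable of $K$, rule~3 shows that all variables of $K$ are cleared, and so $A\cap K=\varnothing$.

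(b) The variables pinned in a phase lie in $R(K)$. By (a) and~\eqref{eq:guide}, the path pins at most $sr$ edges in all. Each of them accounts for at most four default children: one clearing, one release, and two restorations. Every other step of the path pins at least one new edge.

(c) A pattern leaves $E$ only if it touches an edge that is pinned at the resulting child. When that edge is released, its ends join the list. An entry leaves the list only when all patterns of $F$ touching it are back in $E$. So every pattern of $F\setminus E$ touches a pinned edge or a listed point. This gives the first claim, and it gives $E\supseteq F$ at a return leaf. The patterns of $J\setminus F$ all touch $x_i$, which is cleared in the first phase, and they are never restored afterwards. Hence $E=F$ at a return leaf.
\end{proof}

\section{An exponential tail for the tree}\label{sec:tail}

Define the \emph{weight} of a node $\alpha$ carrying $(E,\Gamma)$ to be $w_\alpha=m_\alpha P(\Gamma)$. At a return leaf, $w_\alpha=m_\alpha$. The following proposition supplies what is needed to use Lemma~\ref{lem:flow}.

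\begin{proposition}\label{prop:tail}
For $r\ge1$, the states of the nodes of rank $r$ have total mass at most $5sr(4/7)^rZ(F)$. Moreover, there is a procedure with expected time $\tau\poly(s)$ that outputs each return leaf $\alpha$ with probability exactly $m_\alpha$, and otherwise outputs nothing.
\end{proposition}

We first compare the mass of a node with its weight, and then bound the weights.

\subsection{The mass of a single node}

Every pattern $A\in H_v$ is eligible for $(\varnothing,v)$. The case $r=1$ of~\eqref{eq:guide} therefore gives
\begin{equation}\label{eq:load}
 |A|\le s\quad(A\in H),
 \qquad
 \sum_{A\in H_v}P(A)\le\frac1{32s}\quad\text{for every point }v.
\end{equation}
The next lemma is the usual induction for the lopsided LLL~\cite{ES,LS}.

\begin{lemma}[Deletion]\label{lem:deletion}
For every $E\subseteq H$ and every point $v$,
\[
 z(E)\ge\Bigl(1-\frac1{16s}\Bigr)z(E\setminus H_v).
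\]
Hence $z(E)>0$, and $z(E\setminus H_T)\le(8/7)^rz(E)$ whenever $|T|\le2sr$.
\end{lemma}

\begin{proof}
The last assertions follow by applying the first to $E$ and its subfamilies, since $(1-1/(16s))^{2s}\ge7/8$. We prove the first by induction on $|E|$. Put $E'=E\setminus H_v$, and assume $E'\ne E$. Let $A\in H_v$, and let $T$ be its set of at most $2s$ points. By Lemma~\ref{lem:exchange} and the induction hypothesis,
\[
 z(E'\mid A)\le z(E'\setminus H_T\mid A)\le z(E'\setminus H_T)\le\tfrac87z(E').
\]
A union bound and~\eqref{eq:load} now give
\[
 z(E)\ge z(E')-\sum_{A\in H_v}P(A)z(E'\mid A)
 \ge\Bigl(1-\frac1{28s}\Bigr)z(E').\qedhere
\]
\end{proof}

Let $\alpha$ have rank $r\ge1$, and take $T$ from Lemma~\ref{lem:paths}(c). This set contains the points of $\Gamma$ and has size at most $2sr$. Therefore
\[
 z(E\mid\Gamma)\le z(F\setminus H_T\mid\Gamma)\le z(F\setminus H_T)\le(8/7)^rz(F),
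\]
and so
\begin{equation}\label{eq:node}
 m_\alpha|\Omega_\alpha|=w_\alpha\,z(E\mid\Gamma)\,Z(\varnothing)\le(8/7)^rw_\alpha Z(F).
\end{equation}

\subsection{Generating a random node}

The \emph{label} of a step other than a reveal records the child taken. It is ``default'', a pattern $A$, or, in a release, a pair $(x,A)$. The \emph{script} of a phase is its sequence of labels.

Rules 1, 3 and~4 consult only the core and the sets of pinned, cleared and released variables. The labels determine how these change. Thus an initial part of the script determines the next move, the variable it acts on, and the set $X$ if it is a release, \emph{whatever values have been revealed}. Within the phase, those values affect only whether the path meets a dead leaf and whether a given child exists. We can therefore draw a script before drawing the values.

Put $\beta=1/(8s)$. To draw a label, choose ``default'' with probability $1-\beta$. Otherwise let $v$ be the point restored, the variable cleared, or, in a release, a uniform member of $X$, and draw $A$ from $q(\cdot\mid K,v)$. Abort if nothing is drawn, if $A$ is not eligible for $(K,v)$, or if $A$ has a cleared variable.

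The \emph{generator} with depth limit $h\le\infty$ starts at the root, and it halts at a leaf or at depth $h$. At a restoring move it draws a label, and it descends at once if the label is ``default''. If the label is a pattern, a phase begins, and the generator handles it in two passes.
\begin{enumerate}[leftmargin=*]
\item Draw the rest of the script, up to the end of the phase or to depth $h$, without choosing any revealed value. Let $K^*$ be the union of its patterns.
\item Follow the script down the tree, and abort if a required child does not exist. At each node let $K^+$ consist of the edges of $K^*$ whose variables are not yet released, and put $M=\Gamma\cup K^+$. To reveal $x$, give it its value in a uniformly random assignment containing $M$.
\end{enumerate}
The set $M$ starts as the matching $K^*$ and remains a matching, so the second pass is well defined. Let $g_\alpha$ be the probability that the generator reaches $\alpha$ when $h$ is the depth of $\alpha$.

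\begin{lemma}[Domination]\label{lem:domination}
Every node of rank $r\ge1$ satisfies $g_\alpha\ge2^rw_\alpha$.
\end{lemma}

\begin{proof}
Consider one phase of the path to $\alpha$, cut off at $\alpha$ if it is unfinished. Suppose that it chooses $j$ patterns and takes $t$ default children. Define $K^*$, $K^+$ and $M$ from this part of the path. By Lemma~\ref{lem:paths}(a), its script causes no abort in the first pass.

We check that $M$ is a matching at every node of this part of the path. Let $e\in\Gamma$ and $f\in K^+\setminus\Gamma$. Then $f$ belongs to a pattern chosen later. At that time $e$ is either still pinned, and so compatible with the pattern, or released, and so untouched by it.

Now follow the quantity $mP(M)$, where $m$ is the current multiplicity. At the start of the phase it equals $w_0P(K^*)$, where $w_0$ is the weight of the node that made the restoring move. At the end, $K^+\subseteq\Gamma$, so it equals the weight $w_1$ of the last node. In between it changes as follows.
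\begin{itemize}[leftmargin=*,nosep]
\item Revealing the edge $f$ multiplies it by $P(M\cup\{f\})/P(M)$. This is the probability that the second pass chooses $f$.
\item A clearing move changes neither $m$ nor $M$, since a chosen pattern already lies in $K^+$.
\item A pattern child of a release multiplies it by $1/|X|$. This is the probability of choosing the partner $x$.
\item The default child of a release of $e$ multiplies it by $P(M-e)/(|X|P(M))$. The ratio $P(M-e)/P(M)$ is the number of variables of the block untouched by $M-e$. This is at most $|X|$ because $M\supseteq\Gamma$, so the factor is at most $1$.
\end{itemize}
Let $\pi$ be the product of the probabilities in the first and third items. We have shown that $w_1/w_0\le\pi P(K^*)$. By~\eqref{eq:guide}, the generator follows this phase with probability
\[
 (1-\beta)^t\beta^j\,\pi\prod_{l=1}^jq(A_l\mid K_{l-1},v_l)
 \ \ge\ (1-\beta)^t4^j\,\pi P(K^*)
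 \ \ge\ (1-\beta)^t4^j\,\frac{w_1}{w_0}.
\]
A default step between phases has probability $1-\beta$ and preserves the weight. The root has weight $1$. Multiplying along the path and using Lemma~\ref{lem:paths}(b), we get
\[
 g_\alpha\ge(1-\beta)^{4sr}4^rw_\alpha\ge2^rw_\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
The probabilities $g_\alpha$ at any one depth sum to at most $1$. The nodes of rank $r$ occupy at most $5sr$ depths, so their weights sum to at most $5sr2^{-r}$. Together with~\eqref{eq:node}, this proves the bound on the mass.

For the second assertion, run the generator with $h=\infty$. It reaches a return leaf $\alpha$ with probability $g_\alpha$. Exactly one sequence of choices leads there, so $g_\alpha$ is a product of known numbers. Accept the leaf with probability $m_\alpha/g_\alpha$, which is at most $1$ by Lemma~\ref{lem:domination}.

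It remains to bound the time. The count in Lemma~\ref{lem:paths}(b) applies to every script drawn without an abort, since its patterns form an admissible sequence and avoid cleared variables. Hence, if the generator is still running after $t$ labels, at least $t/(5s)$ of them were patterns. Each label is a pattern only if an independent coin of bias $1/(8s)$ succeeds. By Chernoff's bound this event has probability $\mathrm e^{-\Omega(t/s)}$. The work that follows the $t$-th label has conditional expectation $\tau\poly(st)$, and summing over $t$ gives $\tau\poly(s)$.
\end{proof}

\section{Exact sampling and counting}\label{sec:sampling}

We prove Theorem~\ref{thm:guide}. Solutions exist by Lemma~\ref{lem:deletion}.

\subsection{One round}

An \emph{attempt} from $\sigma\in\Omega(F,\varnothing)$ begins with a fair coin. On heads, start the walk at the root with $\sigma$. On tails, run the procedure of Proposition~\ref{prop:tail}. If it outputs a negative return leaf, start the walk there with $\sigma$. If it does not, the attempt fails and $\sigma$ is kept. A walk that stops at the target is a success, and one that stops at a positive return leaf is a failure. In both cases we keep its final assignment. The round repeats attempts until one succeeds.

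Suppose that $\sigma$ is uniform. Then the walk starts as in Lemma~\ref{lem:flow}, with $\theta=1/(2Z(F))$, and the total mass is finite by Proposition~\ref{prop:tail}. The target has multiplicity $1$, so each solution of $J$ is returned with probability exactly $\theta$. By Lemma~\ref{lem:deletion}, the attempt succeeds with probability
\begin{equation}\label{eq:success}
 \frac{Z(J)}{2Z(F)}\ge\frac{15}{32}.
\end{equation}
At each positive return leaf, all solutions of $F$ have the same exit probability. The event that no walk starts is independent of $\sigma$. Thus the assignment is again a uniform solution of $F$ given failure.

By induction, the number of attempts is geometric with parameter~\eqref{eq:success}. The output of the round is a uniform solution of $J$, independent of that number. Starting from a uniform assignment and running the $n$ rounds gives a uniform solution of $H$.

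\subsection{Running time}

The tree is never built. The walk stores its assignment, the inverse of the assignment, and the path from the root to the current node. At rank $r$ this path has length $O(s(r+1))$. Replaying it determines the next move and decides whether a given pattern lies in $E$. A step of the walk makes at most one exchange and lists the violated patterns at no more than two points. It therefore takes expected time $\tau\poly(s(r+1))$.

By Lemma~\ref{lem:flow} and Proposition~\ref{prop:tail}, an attempt makes at most $5sr(4/7)^r$ expected visits to rank $r\ge1$, and at most one to rank zero. So its expected time is $\tau\poly(s)$. This bound holds given all earlier failures, because the input is then still uniform. By~\eqref{eq:success}, the total expected time is $n\tau\poly(s)$.

\subsection{Counting}

The numbers of attempts in the $n$ rounds are independent. The $i$-th has mean $2Z(F_{i-1})/Z(F_i)$, and its variance is at most the square of its mean. Run the sampler $L=\lceil64n/\delta^2\rceil$ times. Let $Y_i$ be half the average number of attempts in round $i$, and put $Y=\prod_iY_i$. Then
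\[
 \mathbb EY=\frac{Z(\varnothing)}{Z(H)},
 \qquad
 \frac{\operatorname{Var}Y}{(\mathbb EY)^2}\le\Bigl(1+\frac1L\Bigr)^n-1\le\frac{\delta^2}{32}.
\]
By Chebyshev's inequality, $Y$ is within a factor $1\pm\delta/2$ of its mean with probability at least $7/8$. In that case $Z(\varnothing)/Y$ is within a factor $1\pm\delta$ of $Z(H)$. Stopping at eight times the bound on the expected time gives a worst-case bound, with success probability at least $3/4$. This proves Theorem~\ref{thm:guide}.

\section{A guide for arbitrary predicates}\label{sec:predicates}

We prove Theorem~\ref{thm:main}. Let $H$ have one pattern for each constraint and each matching on its scope that violates it. The load of a point $v$ is then $\sum_{A\in H_v}P(A)$. The family $H$ is never written down. To list the patterns in a matching that touch $v$, we evaluate the at most $d$ constraints on the variable of the edge at $v$.

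\paragraph{The halo.}
A pattern can become much more likely given $K$ in two ways. It may share an edge with $K$, or it may lie in blocks where $K$ has used up many values. The halo removes both possibilities. Call a block of size $N$ \emph{crowded} if $K$ has more than $N/(2k)$ edges in it. Let $U(K)$ consist of $\vbl(K)$ and all variables of crowded blocks. Let $R(K)$ consist of $U(K)$ and all variables that share a constraint with a member of $U(K)$. This map is monotone, and
\[
 |R(K)|\le kd\,|U(K)|\le2k^2d\,|K|.
\]
Since $|K_r|\le kr$, the first condition of~\eqref{eq:guide} holds with $s=2k^3d$.

Let $A$ be eligible for $(K,v)$. It has a variable outside $R(K)$, so it has none in $U(K)$. Thus it is disjoint from $K$ and meets no crowded block. Consider a block of size $N$ that $A$ meets, and let $K$ have $t$ edges there. The edges of $A$ in this block contribute factors $1/(N-j)$ to $P(A)$ and factors $1/(N-j-t)$ to $P(K\cup A)/P(K)$, where $0\le j<k$. If $t\ge1$, then $N\ge2kt$, and so $t/(N-j)\le2t/N\le1/k$. Hence
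\begin{equation}\label{eq:four}
 \frac{P(K\cup A)}{P(K)}\le\Bigl(1-\frac1k\Bigr)^{-k}P(A)\le4P(A).
\end{equation}

\paragraph{The proposals.}
For $A\in H_v$, put $q(A\mid K,v)=128sP(A)$. These numbers sum to at most $256k^3d\lambda\le1/2$. Multiplying~\eqref{eq:four} along an admissible sequence gives the second condition of~\eqref{eq:guide}.

We must draw from $q$ using only evaluations of the predicates. A \emph{trial} at $v$ proceeds as follows. If $v$ is a variable, put $x=v$. If it is a value, choose a uniform variable $x$ of its block. Choose $j\in\{1,\ldots,d\}$ uniformly and take the $j$-th constraint on $x$, failing if there is none. Draw the values on its scope from a uniform assignment, conditioned on $x$ taking the value $v$ when $v$ is a value. The trial succeeds if the constraint is violated. It produces each $A\in H_v$ with probability $P(A)/d$. Its success probability $\rho$ is unknown, but $C\rho\le1/2$ for $C=128sd$. We use the following result.

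\begin{theorem}[Linear Bernoulli factory; Huber~\cite{Huber}]
Given $C>1$ and independent tosses of a coin whose unknown bias $\rho$ satisfies $C\rho\le1/2$, one can produce a toss of bias exactly $C\rho$ using $O(C)$ tosses and steps in expectation.
\end{theorem}

Toss a coin of bias $C\rho$. On tails, output nothing. On heads, run fresh trials until one succeeds, and output its pattern. This outputs $A$ with probability $CP(A)/d=q(A\mid K,v)$, and it uses $O(C)$ trials in expectation. Thus Theorem~\ref{thm:guide} applies with $\tau=\poly(k,d)$, which proves Theorem~\ref{thm:main}.

\paragraph{The dependence on the arity.}
Take $b2^b$ groups, each made of $b$ blocks of size two. For each group, a constraint on the first variables of its blocks forbids that all $b$ permutations be the identity. One further constraint, on all the second variables, demands that this happen in some group. There is no solution, although $d=1$, $\lambda\le2^{1-b}$, and $k=b^22^b$. So the factor $k^3$ in Theorem~\ref{thm:main} cannot be replaced by $o(k/\log^2k)$.

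\section{Guides for the linear regime}\label{sec:linear}

For a matching $M$, let $\omega(M)$ be the product of $3/N$ over its edges, where $N$ is the size of the edge's block. The geometric mean of $N,N-1,\ldots,N-t+1$ is at least $(N!)^{1/N}\ge N/\mathrm e$. Hence $P(M)\le\omega(M)$ for every $M$.

\begin{lemma}\label{lem:weights}
Let $R$ be a halo satisfying the first condition of~\eqref{eq:guide}. Suppose that for all $K$ and $v$,
\begin{equation}\label{eq:overlap}
 \sum_{A\text{ eligible for }(K,v)}\omega(A\setminus K)\le\frac1{32s}.
\end{equation}
Then setting $q(A\mid K,v)=32s\,\omega(A\setminus K)$ for eligible $A$ gives a guide of width $s$.
\end{lemma}

\begin{proof}
These are subprobability distributions by~\eqref{eq:overlap}. Along an admissible sequence, the product of the numbers $\omega(A_i\setminus K_{i-1})$ is $\omega(K_r)\ge P(K_r)$.
\end{proof}

In both proofs below $H$ has polynomial size, so the operations in Theorem~\ref{thm:guide} can be carried out by scanning it.

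\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Discard repeated patterns. Take $R(K)=\vbl(K)$ and $s=2$, and write $\gamma=1/768$. If $K$ touches $v$, an eligible pattern consists of the edge of $K$ at $v$ and one edge outside $K$. The sum in~\eqref{eq:overlap} is then at most $3\gamma$. Otherwise eligible patterns are disjoint from $K$. Those of size one contribute at most $3\gamma$, and those of size two contribute at most $N\cdot(3/N)\cdot3\gamma$. The total is at most $12\gamma=1/64$, as required.
\end{proof}

For Latin transversals, the variables are the rows and the values are the columns. Two cells in distinct rows and columns form a pattern if they hold the same symbol. For placements of two graphs, $(x,u)$ and $(x',u')$ form a pattern if $xx'$ is an edge of the first graph and $uu'$ is an edge of the second. Each edge $(x,u)$ then lies in at most $D_1D_2$ patterns. This gives the two examples in the introduction.

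\begin{proof}[Proof of Theorem~\ref{thm:rainbow}]
Use one block, with the vertices of $G$ as variables and those of $K_N$ as values. For each pair of distinct edges of $G$, the patterns are the matchings on their three or four ends that give their images the same color. Let $R(K)$ consist of $\vbl(K)$ and its neighbors in $G$, so that we may take $s=8D$. Let $b$ bound the number of uses of a color.

Suppose that one edge $f$ of the pair and its image are fixed, and that no end of the other edge $f'$ lies in $\vbl(K)$. If $f'$ is disjoint from $f$, there are at most $DNb$ choices for $f'$ and the values of its ends. Each contributes a factor $9/N^2$ to $\omega(A\setminus K)$. If $f'$ meets $f$, there are at most $2Db$ choices, each contributing $3/N$. These factors sum to at most $15Db/N$.

Suppose first that $K$ does not touch $v$, so that eligible patterns are disjoint from $K$. Let $f$ be an edge of the pair that has $v$ as an end or as the value of an end. There are at most $DN^2$ choices for $f$ and the values of its ends, each contributing $9/N^2$. So the sum in~\eqref{eq:overlap} is at most $135D^2b/N$.

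Suppose next that $K$ touches $v$. An eligible pattern contains the edge of $K$ at $v$. Let $x$ be its variable, and let $f$ be an edge of the pair with end $x$. Both ends of $f$ lie in $R(K)$. So $f'$ has an end outside $R(K)$, and therefore no end in $\vbl(K)$. There are at most $D$ choices for the other end of $f$. Its value is either fixed by $K$, or has at most $N$ choices that contribute $3/N$ each. So the sum is at most $45D^2b/N$.

In both cases~\eqref{eq:overlap} holds, because $32\cdot8D\cdot135D^2b/N=34560D^3b/N\le1$. Every copy of $G$ corresponds to exactly $|\operatorname{Aut}(G)|$ assignments, so a uniform solution gives a uniform rainbow copy. The count obtained is that of labeled copies, that is, of rainbow embeddings of $G$, and this is how the counting assertion of the theorem is to be read.
\end{proof}

\end{document}
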